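\documentclass{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cur}[1]{[\![#1]\!]}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Boundary regularity for the anisotropic Plateau problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an oriented hypersurface which minimizes a parametric elliptic functional is regular at every point of a $C^{1,\alpha}$ boundary. This extends the Hardt-Simon theorem from area to general elliptic integrands, in all dimensions and for any boundary multiplicity. In place of the monotonicity formula we use barriers, obtained by bending and re-stacking the half-hyperplanes that emanate from the boundary.
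\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the boundary behavior of hypersurfaces that minimize a parametric elliptic functional
\begin{equation}\label{PEF}
A_{\Phi}(T;\,V) = \int_{V} \Phi(X,\,\nu)\,d\|T\|.
\end{equation}
Here $T$ is a locally integral $n$-current in an open set $U \subset \R^{n+1}$, $n \geq 2$, with unit normal $\nu$. The integrand $\Phi(X,\,p)$ is positively one-homogeneous in $p$, it is smooth and positive on $U \times \mathbb{S}^n$, and $D_p^2\Phi$ is positive definite on $p^{\perp}$. We do not assume that $\Phi$ is even. We say that $T$ minimizes $A_{\Phi}$ if its energy cannot be lowered by adding the boundary of a compactly supported integral current.

In the interior, minimizers are smooth away from a set of vanishing $\mathcal{H}^{n-2}$ measure by work of Almgren-Schoen-Simon \cite{ASS}, and Morgan \cite{Mor} showed that singularities occur already in $\R^4$. We refer to \cite{DR} for a recent account of the theory. At the boundary, the case of the area functional was settled in 1979. Following Allard's theorem for points of density $1/2$ \cite{All2}, Hardt and Simon \cite{HS} proved that an area-minimizing hypersurface has no singularities on a $C^{1,\alpha}$ boundary, in any dimension. White \cite{W} allowed the boundary to have multiplicity, and Steinbr\"{u}chel \cite{St} treated Riemannian manifolds. These results depend on the monotonicity formula, which is special to area \cite{All1}.

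For general integrands, Hardt \cite{H} proved regularity at boundary points of small excess, and for hypersurfaces whose boundary lies on the boundary of a uniformly convex body. Duzaar and Steffen \cite{DS} sharpened the small excess theorem, and De Rosa and Resende \cite{DRR} studied stationary Lipschitz graphs. In each case one knows in advance that a single sheet arrives at the boundary. To our knowledge it has remained open whether the Hardt-Simon theorem holds for (\ref{PEF}) with no such information. We show that it does:

\begin{thm}\label{Main}
Let $\Gamma \subset U$ be an oriented, properly embedded, $(n-1)$-dimensional submanifold of class $C^{1,\alpha}$, with $0 < \alpha < 1$. Assume that $T$ minimizes $A_{\Phi}$ in $U$ and that $\partial T = m\cur{\Gamma}$ in $U$ for an integer $m \geq 1$. Then each point of $\Gamma$ has a neighborhood in which one of the following holds.
\begin{enumerate}[(i)]
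\item $T = \cur{\Sigma_1} + \dots + \cur{\Sigma_m}$, where the $\Sigma_i$ are embedded $C^{1,\alpha}$ hypersurfaces with boundary $\Gamma$, smooth away from $\Gamma$. Any two of them either coincide or meet only along $\Gamma$.
\item $\spt T$ is a smooth embedded hypersurface containing $\Gamma$. For some integer $Q \geq 1$, the multiplicity of $T$ is $Q$ on one side of $\Gamma$ and $Q + m$ on the other.
\end{enumerate}
\end{thm}

\noindent Both alternatives occur for area, the second for two concentric circles in a plane with the same orientation. Since $\Phi$ may depend on $X$, the theorem also applies in manifolds. For the Plateau problem it gives:

\begin{cor}\label{Plateau}
Assume that $\Phi$ is independent of $X$, that $\Gamma \subset \R^{n+1}$ is compact and connected, and that $T$ is a compactly supported minimizer with $\partial T = \cur{\Gamma}$. Then near $\Gamma$ the current $T$ is a $C^{1,\alpha}$ hypersurface with boundary, of multiplicity one. When $n = 2$, it is a compact connected embedded surface with boundary $\Gamma$, and in particular it has finite genus.
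\end{cor}

Our starting point is the solution of the anisotropic Bernstein problem by Mooney and Yang \cite{MY}. They take a foliation by minimizers, perturb its leaves so that their anisotropic mean curvature has a strict sign, and re-stack the leaves by composing with a concave function of one variable. We apply this scheme to the half-hyperplanes bounded by a flat $\Gamma$. These are the level sets of the angle $\theta$ around $\Gamma$, so we work on the universal cover of the complement of $\Gamma$. There $T$ becomes the boundary of a single set $E$.

The first step is to build a barrier. In cylindrical coordinates $(z,\,r,\,\theta)$ around $\Gamma$ it is
$$\psi = r^{\alpha} - \kappa|z|^2 - be^{-\theta}.$$
The first two terms bend the leaves, and the last one re-stacks them. Because $-e^{-\theta}$ is bounded above, a level set of $\psi$ can wind around $\Gamma$ infinitely many times. This lets us compare it with a minimizer about which we only know that it has finite mass. The outcome is a Harnack-type inequality for $e^{-\theta}$, which bounds the winding of $T$ and its mass ratios.

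The second step is to study blow-ups. We do not know at this stage that they are cones. However, the same inequality shows that they contain the two half-hyperplanes at the extreme values of $\theta$, and it follows that these values differ by a multiple of $2\pi$.

The final step is to place an auxiliary minimizer between $E$ and one of its images under the deck group. This minimizer lies in a thin wedge, so it is regular, and a Hopf lemma forces it to be a sheet of $T$. We then remove sheets one after another.

Several ingredients have antecedents besides \cite{MY}. The angle function, and the use of a Hopf lemma to make sheets coincide, go back to \cite{HS}, and the reduction to $m = 1$ is from \cite{W}. Extremal slopes serve as a substitute for monotonicity in \cite{H} and in the work of De Philippis and Maggi on capillarity \cite{DM}, and the argument is akin to Krylov's boundary estimate \cite{K}. Covering spaces were used for soap films by Brakke \cite{B}. We compare with barriers by sub-calibration as in \cite{DP}; see also \cite{QWW}, where a bent foliation is used in this way along the axis of a singular cylinder.

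In Section \ref{Foliation} we collect known results and pass to the cover. Section \ref{SuperSub} contains the barrier and the Harnack-type inequality. Section \ref{Sheets} treats regular sheets, and Section \ref{Blowups} treats blow-ups. Theorem \ref{Main} and Corollary \ref{Plateau} are proved in Section \ref{Proof}, and Section \ref{Discussion} contains some closing comments.

\section{Foliation}\label{Foliation}

\subsection{Previous Results}
If $F$ is a set of locally finite perimeter, we orient $\partial\cur{F}$ by the outer normal and write $A_{\Phi}(F;\,V)$ for its energy. More generally, an integer-valued $BV$ function $g$ defines a current $\partial\cur{g}$ with normal measure $-Dg$. In a ball, every locally integral $n$-current without boundary has this form \cite{Fed}. We will use the inequality
\begin{equation}\label{Submodular}
A_{\Phi}(F \cup F';\,V) + A_{\Phi}(F \cap F';\,V) \leq A_{\Phi}(F;\,V) + A_{\Phi}(F';\,V).
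\end{equation}

We write $S \leq T$ if $\|T\| = \|S\| + \|T - S\|$. In that case the energies of $S$ and $T - S$ add up to that of $T$. Since $A_{\Phi}$ is subadditive, \emph{if $T$ is a minimizer and $S \leq T$, then $S$ is a minimizer}. By the coarea formula this applies to the boundaries of the level sets $\{g \geq k\}$ when $T = \partial\cur{g}$. For a minimizing set $F$ we use the open representative for which $\partial F$ is the support of the perimeter measure.

The following facts are classical. For (A) and (B) see \cite{ASS}, \cite{DM}, \cite{Fed}.

\begin{enumerate}[(A)]
\item If $F$ minimizes in $B_{2\rho}(X)$ and $X \in \partial F$, then $F$ and its complement each have volume at least $c\rho^{n+1}$ in $B_{\rho}(X)$, and $F$ has perimeter at least $c\rho^n$ there. Here $c > 0$ depends only on $n$ and on upper and lower bounds for $\Phi$. Thus $\mathcal{H}^n$-almost every point of $\partial F$ lies in the reduced boundary $\partial^*F$. Minimizers with a common boundary and locally bounded mass, for integrands that converge locally uniformly, subconverge to a minimizer for the limit integrand.

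\item There is $\eta_0 > 0$, depending only on $n$ and on the constant $\Lambda$ in (\ref{Elliptic}) below, with the following property. Assume that $\Phi$ and its first two $p$-derivatives are $\eta_0$-Lipschitz in $X$ for $|p| = 1$, that $F$ minimizes in $B_1$, and that $\{X_{n+1} < -\eta_0\} \subset F \subset \{X_{n+1} < \eta_0\}$ in $B_1$. Then in $B_{1/2}$ the set $F$ is the subgraph of a function whose gradient is at most $1/10$.

\item If $\Phi$ is smooth, $T$ is a minimizer and $\partial T = 0$, then away from a closed set of $\mathcal{H}^{n-2}$ measure zero, $T$ is locally an integer multiple of a smooth embedded hypersurface \cite{ASS}.

\item If $\Phi$ is smooth, a Lipschitz function with minimizing graph is smooth in the interior of its domain \cite{GT}. If the domain and the boundary values are $C^{1,\alpha}$ near a boundary point, then the function is $C^{1,\alpha}$ up to the boundary near that point \cite{GG}. By interior Schauder estimates its Hessian is then at most $Cd^{\alpha-1}$, where $d$ is the distance to the boundary. Finally, two such functions on a connected domain that agree on an open set are equal \cite{Ar}.
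\end{enumerate}

\subsection{Straightening the Boundary}
We work near $0 \in \Gamma$ and write
$$X = (z,\,y) \in \R^{n-1} \times \R^2, \quad y = (y_1,\,y_2) = r(\cos\theta,\,\sin\theta).$$
We may assume that $\Gamma = \{y = \gamma(z)\}$ with $\gamma(0) = 0$ and $D\gamma(0) = 0$. Let $\gamma_r$ be the mollification of $\gamma$ at scale $r$ with an even kernel, and let
$$\Theta(z,\,y) = (z,\, y + \gamma_{|y|}(z)).$$
Near the origin $\Theta$ is a $C^{1,\alpha}$ diffeomorphism with $D\Theta(0) = I$, and it maps $\{y = 0\}$ to $\Gamma$. It is smooth where $r > 0$, with $|D^2\Theta| \leq Cr^{\alpha-1}$ and $|D^3\Theta| \leq Cr^{\alpha-2}$. The pullback of $T$ minimizes for the integrand $\Phi(\Theta(X),\,\operatorname{cof}D\Theta(X)\,p)$, which we again call $\Phi$.

After a dilation we may thus assume that $\Gamma = \{y = 0\}$, that $T$ minimizes in $B_3$, and that for $|p| = 1$,
\begin{equation}\label{Elliptic}
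\Phi \geq \Lambda^{-1}, \quad D_p^2\Phi|_{p^{\perp}} \geq \Lambda^{-1}I, \quad |D_p^j\Phi| \leq \Lambda \quad (0 \leq j \leq 3),
\end{equation}
\begin{equation}\label{XDependence}
|D_X^iD_p^j\Phi| \leq \epsilon\, r^{\alpha - i} \quad (i = 1,\,2, \quad 0 \leq j \leq 2).
\end{equation}
Replacing $T$ by $\rho^{-1}T$ preserves $\Lambda$ and replaces $\epsilon$ by $\rho^{\alpha}\epsilon$, so we can take $\epsilon$ as small as we please. The dilated integrands converge to the smooth integrand $\Phi_0 = \Phi(0,\,\cdot)$.

\subsection{Unwinding the Minimizer}
The universal cover of $\R^{n+1} \setminus \Gamma$ is the set of $(z,\,r,\,\theta)$ with $r > 0$ and $\theta \in \R$. We give it the flat metric and lift $\Phi$ to it. Let $\pi$ be the projection, let $\tau$ be the deck transformation $\theta \mapsto \theta + 2\pi$, and let $\widetilde{V} = \pi^{-1}(V)$. We say that a statement holds \emph{over} $V$ if it holds in $\widetilde{V}$.

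The cover is foliated by the \emph{pages} $P_{\omega} = \{\theta = \omega\}$. We denote by $\cur{P_{\omega}}$ the corresponding half-hyperplane in $\R^{n+1}$, oriented by $e_{\theta}$. After a reflection if necessary, $\partial\cur{P_{\omega}} = \cur{\Gamma}$. Hence
$$T = m\cur{P_0} + \partial\cur{g}$$
for some integer-valued $g \in BV_{loc}(B_3)$. The function
$$f = g \circ \pi - m\lfloor \theta/2\pi \rfloor$$
satisfies $f \circ \tau = f - m$, and $\partial\cur{f}$ is the lift of $T$.

For $0 \leq j < m$ let $T_j = \cur{P_0} + \partial\cur{g_j}$, where $g_j = \lfloor (g+j)/m \rfloor$. The lift of $T_j$ is the sum of the boundaries of the sets $\{f \geq km - j\}$, $k \in \mathbb{Z}$. By the coarea formula, and since $n$-rectifiable currents do not charge $\Gamma$,
\begin{equation}\label{Splitting}
T = \sum_j T_j, \quad \|T\| = \sum_j \|T_j\|, \quad \partial T_j = \cur{\Gamma}.
\end{equation}
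In particular each $T_j$ is a minimizer. From now until the proof of Theorem \ref{Main} we assume that $m = 1$, and we define
$$E = \{f \geq 0\}.$$

\begin{lem}\label{Lift}
Let $V \Subset B_3$ be open.
\begin{enumerate}[(a)]
\item We have $\tau^{-1}E \subset E$. The current $T$ is the projection of $\partial\cur{E}$, with no cancellation, and $A_{\Phi}(T;\,V) = A_{\Phi}(E;\,\widetilde{V})$.
\item If $E \triangle F$ has finite volume and $\pi(E \triangle F) \Subset V$, then $A_{\Phi}(E;\,\widetilde{V}) \leq A_{\Phi}(F;\,\widetilde{V})$.
\item Over each compact subset of $B_3 \setminus \Gamma$ we have $\{\theta < -M\} \subset E \subset \{\theta < M\}$ for some $M$.
\item For each $\omega \in \R$, the function $1/r$ is integrable on $E \cap \{\theta > \omega\} \cap \widetilde{V}$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $\{f \geq k\} = \tau^{-k}E$, part (a) is the coarea formula.

For (b) we may assume that $F$ has finite perimeter over $V$. The function $\sum_k (\chi_F - \chi_E) \circ \tau^k$ descends to an integer-valued $h \in L^1(V)$ with compact support and finite variation in $V \setminus \Gamma$. As $\mathcal{H}^n(\Gamma) = 0$, the truncations of $h$, and hence $h$ itself, belong to $BV(V)$ and have no variation on $\Gamma$. The competitor $T + \partial\cur{h}$ is the projection of $\partial\cur{F}$, so its energy is at most that of $F$.

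The sets $\{f \geq k\}$ are minimizers by (b), and their perimeters in a small ball of the cover have a finite sum. By (A), only finitely many of their boundaries meet the concentric ball of half the radius. Thus $f$ is locally bounded, and (c) follows from $f \circ \tau = f - 1$.

Finally, $E \cap \{\theta \geq 2\pi k\}$ has $(g(X) - k + 1)_+$ points over almost every $X$. Part (d) follows from the inequality $\int |h|/r \leq \int |Dh|$ for compactly supported $h \in BV$, which comes from $\dv(y/r) = 1/r$.
\end{proof}

\begin{rem}\label{Reflection}
Let $R$ be the reflection $\theta \mapsto -\theta$. It takes the complement of $E$ to a set of the same kind as $E$, for the integrand $\Phi(RX,\,-Rp)$, which again satisfies (\ref{Elliptic}) and (\ref{XDependence}). Every statement below about a set therefore has a mirror image about its complement. We are also free to rotate the $y$ plane, that is, to add a constant to $\theta$.
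\end{rem}

\section{Super and Sub Solutions}\label{SuperSub}
We construct supersolutions only, since subsolutions are their mirror images. We fix the constants
$$\kappa = \frac{\alpha}{20n\Lambda^2}, \quad \epsilon_0 = \frac{\alpha}{16(n+1)\Lambda}, \quad \delta = (\kappa/2)^{1/\alpha}.$$

\subsection{Supersolution}
For $b > 0$ we define on the cover
$$\psi = r^{\alpha} - \kappa|z|^2 - be^{-\theta}, \quad \xi = D_p\Phi(X,\,\nabla\psi).$$
The quantity $\dv\xi$ is the anisotropic mean curvature of the level sets of $\psi$.

\begin{prop}\label{Barrier}
We have $\dv\xi > 0$ at every point where $|z| \leq 1$, $r \leq 1$ and $\epsilon(2 + be^{-\theta}) \leq 3\epsilon_0$.
\end{prop}
\begin{proof}
Let $\beta = be^{-\theta}$ and
$$N = \nabla\psi = \alpha r^{\alpha-1}e_r + \frac{\beta}{r}e_{\theta} - 2\kappa z,$$
so that $0 < |N| \leq (2+\beta)/r$. For a vector $\zeta = \zeta_z + \zeta_y$ with $\zeta_y = \zeta_re_r + \zeta_{\theta}e_{\theta}$ we compute
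$$D^2\psi(\zeta,\,\zeta) = \alpha r^{\alpha-2}\left((\alpha-1)\zeta_r^2 + \zeta_{\theta}^2\right) - \frac{\beta\zeta_{\theta}}{r^2}(2\zeta_r + \zeta_{\theta}) - 2\kappa|\zeta_z|^2.$$
If $\zeta \perp N$, then $\beta\zeta_{\theta}/r = 2\kappa z \cdot \zeta_z - \alpha r^{\alpha-1}\zeta_r$. Substituting this eliminates $\beta$:
\begin{align*}
D^2\psi(\zeta,\,\zeta) &= \alpha r^{\alpha-2}\left((1+\alpha)\zeta_r^2 + \zeta_r\zeta_{\theta} + \zeta_{\theta}^2\right) - \frac{2\kappa}{r}(z \cdot \zeta_z)(2\zeta_r + \zeta_{\theta}) - 2\kappa|\zeta_z|^2 \\
&\geq r^{\alpha-2}\left(\frac{\alpha}{2}|\zeta_y|^2 - 5\kappa|\zeta|^2\right).
\end{align*}
The matrix $D_p^2\Phi(X,\,N)$ annihilates $N$, and its eigenvalues on $N^{\perp}$ lie between $(\Lambda|N|)^{-1}$ and $\Lambda|N|^{-1}$. Moreover, $N^{\perp}$ contains a unit vector in the $y$ plane. Hence
$$\Phi_{p_ip_j}(X,\,N)\psi_{ij} \geq \frac{r^{\alpha-2}}{|N|}\left(\frac{\alpha}{2\Lambda} - 5n\Lambda\kappa\right) \geq \frac{\alpha\, r^{\alpha-1}}{4\Lambda(2+\beta)}.$$
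The remaining term in $\dv\xi$ is $\Phi_{X_ip_i}(X,\,N)$. By (\ref{XDependence}) its size is at most $(n+1)\epsilon r^{\alpha-1}$, which is at most three quarters of the right side above.
\end{proof}

\subsection{Comparison}
The next lemma requires no information about how a set approaches $\Gamma$.

\begin{lem}\label{Comparison}
Let $\Omega \subset \{|z| < 1,\, r < 1\}$ be open and let $F \subset E$ have finite perimeter over $\Omega$. Let $t \in \R$, and assume that $\epsilon(2 + be^{-\theta}) \leq 3\epsilon_0$ in $\{\psi > t\} \cap \widetilde{\Omega}$. Assume also that for each $s > t$ the set $D_s = F \cap \{\psi > s\} \cap \widetilde{\Omega}$ satisfies
$$\pi(D_s) \Subset \Omega, \quad A_{\Phi}(F;\,\widetilde{\Omega}) \leq A_{\Phi}(F \setminus D_s;\,\widetilde{\Omega}).$$
Then $\psi \leq t$ almost everywhere in $F \cap \widetilde{\Omega}$.
\end{lem}
\begin{proof}
All sets below are intersected with $\widetilde{\Omega}$. On $\{\psi > t\}$ we have $be^{-\theta} < 1 - t$, so $\theta$ is bounded below and $|\nabla\psi| \leq C/r$ there. By Lemma \ref{Lift}(d) and the coarea formula, for almost every $s > t$ the slice $F \cap \{\psi = s\}$ has finite area and $\partial^*F \cap \{\psi = s\}$ has zero area. For such $s$ the energy inequality says that
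\begin{equation}\label{Cut}
\int_{\partial^*F \cap \{\psi > s\}} \Phi(X,\,\nu) \leq \int_{F \cap \{\psi = s\}} \Phi\left(X,\,\frac{\nabla\psi}{|\nabla\psi|}\right).
\end{equation}
Let $\chi_{\sigma}(r)$ be an increasing cutoff that vanishes for $r \leq \sigma$, equals $1$ for $r \geq 2\sigma$, and has derivative at most $2/\sigma$. By Lemma \ref{Lift}(c), the set $D_s \cap \{r \geq \sigma\}$ is relatively compact in the cover, so we can apply the divergence theorem to $\chi_{\sigma}\xi$ on $D_s$. The term containing $\nabla\chi_{\sigma}$ is bounded by $C\int_{D_s \cap \{r < 2\sigma\}} r^{-1}$, which tends to zero with $\sigma$. Since $\dv\xi > 0$ and $D_s$ has finite perimeter, we obtain
$$\int_{D_s} \dv\xi = \int_{\partial^*F \cap \{\psi > s\}} \xi \cdot \nu - \int_{F \cap \{\psi = s\}} \xi \cdot \frac{\nabla\psi}{|\nabla\psi|}.$$
By convexity and homogeneity, $\xi \cdot \nu \leq \Phi(X,\,\nu)$ for every $\nu$, with equality in the direction of $\nabla\psi$. Thus the right side is nonpositive by (\ref{Cut}), and $|D_s| = 0$.
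\end{proof}

\begin{rem}\label{Touching}
The same computation, with no cutoff, gives the usual touching principle away from $\Gamma$. Let $F$ minimize near $X_0 \in \partial F$, and let $\phi$ be smooth with $\phi(X_0) = 0$ and $\nabla\phi(X_0) \neq 0$. If $F \subset \{\phi \leq 0\}$ near $X_0$, then $\dv(D_p\Phi(X,\,\nabla\phi)) \leq 0$ at $X_0$. Otherwise we could use $\phi - |X - X_0|^4$ in place of $\psi$, with $s < 0$ small. Passing to complements, the reverse inequality holds if $\{\phi < 0\} \subset F$ near $X_0$.
\end{rem}

\subsection{Harnack-type Inequality}
Let
$$Z = \{|z| < 1,\, r < \delta\}, \quad Z' = \{|z| \leq 1,\, r = \delta\}.$$
Closures of subsets of the cover are taken in the cover.

\begin{prop}\label{Harnack}
Let $-\infty < M_0 < M_1 \leq \infty$. Assume that on $\overline{E}$ we have $\theta \leq M_0$ over $Z'$ and $\theta \leq M_1$ over $\overline{Z}$. If $\epsilon \leq \epsilon_0(1 - e^{M_0 - M_1})$, then
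$$e^{-\theta} \geq \frac{1}{4}e^{-M_0} + \frac{3}{4}e^{-M_1} \quad \text{on } E \text{ over } B_{\delta}.$$
\end{prop}
\begin{proof}
We choose
$$b = \frac{\kappa}{e^{-M_0} - e^{-M_1}}, \quad t = -\frac{\kappa}{2} - be^{-M_1} = \frac{\kappa}{2} - be^{-M_0}.$$
Over $\overline{Z}$ we have $r^{\alpha} \leq \kappa/2$. Thus $\psi > t$ implies $be^{-\theta} < be^{-M_0} = \kappa/(1 - e^{M_0 - M_1})$, and so $\epsilon(2 + be^{-\theta}) \leq 3\epsilon_0$.

On $\overline{E}$ we have $\psi \leq \kappa/2 - be^{-M_0} = t$ over $Z'$. We also have $\psi \leq t + \kappa(1 - |z|^2)$ on $\overline{E}$ over $\overline{Z}$. For $s > t$, the second inequality keeps $\pi(D_s)$ away from $\{|z| = 1\}$. The first one, together with Lemma \ref{Lift}(c), keeps it away from $Z'$. By Lemma \ref{Lift}(b) and (d) we can apply Lemma \ref{Comparison} with $F = E$ and $\Omega = Z$. It follows that $\psi \leq t$ on $E$ over $Z$. Where $|z| \leq 1/2$ this gives $be^{-\theta} \geq \kappa/4 + be^{-M_1}$, which is the claim.
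\end{proof}

\section{Regular Sheets}\label{Sheets}
We identify the sector $\{|\theta| < \pi/2\}$ with the half-space $\{y_1 > 0\}$. We write $x = (z,\,y_1) \in \R^n$ and $B_{\rho}^+ = \{|x| < \rho,\, y_1 > 0\}$. The anisotropic mean curvature of a graph $\{y_2 = v(x)\}$, oriented upward, is
$$H(v) = -\sum_{i,\,j \leq n} \Phi_{p_ip_j}v_{ij} + \sum_{i \leq n+1} \Phi_{X_ip_i},$$
where $\Phi$ is evaluated at $X = (x,\,v)$ and $p = (-\nabla v,\,1)$. A \emph{regular sheet} is, up to a rotation of the $y$ plane, the graph of a function $w \in C^{1,\alpha}(\overline{B_{\rho}^+}) \cap C^{\infty}(B_{\rho}^+)$ such that
$$H(w) = 0, \quad w|_{\{y_1 = 0\}} = 0, \quad |D^2w| \leq Cy_1^{\alpha-1}.$$

\subsection{Minimizers in a Wedge}
The following is a form of the one-sheeted regularity theorem of \cite{H} and \cite{DS}.

\begin{lem}\label{Wedge}
There is $\eta > 0$, depending only on $n$ and $\Lambda$, such that the following holds when $\epsilon \leq \eta$. If $F$ is locally minimizing over $B_{1/2}$ and
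$$\{\theta < -2\eta\} \subset F \subset \{\theta \leq 2\eta\}$$
there, then $\partial F$ is a regular sheet near the origin.
\end{lem}
\begin{proof}
For $x \in B_{1/4}^+$ we rescale the ball $B_{y_1/2}(x,\,0)$ to unit size. The hypotheses of (B) hold if $\eta$ is small. Thus $\partial F$ is near the origin the graph of a function $w$ with $|\nabla w| \leq 1/10$, and $w$ vanishes on $\{y_1 = 0\}$ by the wedge condition. Since $D\Theta(0) = I$, the image of this graph under $\Theta$ is, near the origin, a Lipschitz graph over a $C^{1,\alpha}$ domain with $C^{1,\alpha}$ boundary values. It minimizes for the original smooth integrand. We apply (D) and transform back, using the bounds on $\Theta$.
\end{proof}

\subsection{Contact with a Regular Sheet}
We next prove a strong maximum principle and a Hopf lemma in which only one of the two surfaces is assumed regular. For the first of these compare \cite{SW}.

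\begin{lem}\label{Contact}
Let $\Sigma$ be a regular sheet, given by a function $w$ on $B_{\rho}^+$. Assume that $F$ minimizes in $B_{\rho}^+ \times (-L,\,L)$, where $L > \sup|w|$, and contains the part of this cylinder below $\Sigma$. Then either $\Sigma \subset \partial F$, or $\Sigma \cap \partial F = \emptyset$. In the second case there is $\lambda > 0$ such that, near the origin,
$$\{y_1 > 0,\ y_2 < w + \lambda(y_1 - 3|z|^2)\} \subset F.$$
\end{lem}
\begin{proof}
Let $K$ be the complement of $F$ in the cylinder. It is relatively closed, and $y_2 \geq w$ on $K$. Let $\varphi(x)$ be smooth and let $\lambda > 0$ satisfy $\lambda|\nabla\varphi| \leq 1$. Suppose that the restriction of $y_2 - w - \lambda\varphi$ to $K$ has a local minimum $-s \leq 0$ at a point over $x$. Then $v = w + \lambda\varphi - s$ satisfies $0 \leq v - w \leq \lambda\varphi$ at $x$, and $H(v)(x) \geq 0$ by Remark \ref{Touching}. We subtract $H(w) = 0$ and use (\ref{Elliptic}), (\ref{XDependence}) and the bound on $D^2w$. This gives
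\begin{equation}\label{Linearized}
a_{ij}\varphi_{ij} \leq Cy_1^{\alpha-1}\left(|\nabla\varphi| + \frac{\varphi}{y_1}\right) \quad \text{at } x,
\end{equation}
where $a_{ij} = \Phi_{p_ip_j}((x,\,v),\,(-\nabla v,\,1))$. The constant $C$ and the ellipticity constants of $a_{ij}$ do not depend on $\varphi$ or $\lambda$.

Assume that the contact set $\{x : (x,\,w(x)) \in K\}$ is neither empty nor all of $B_{\rho}^+$. Then some closed ball $\overline{B_{\sigma}(x_0)} \subset B_{\rho}^+$ meets it in exactly one point $x_1$, which lies on $\partial B_{\sigma}(x_0)$. For $k$ large, the function
$$\varphi = e^{-k|x - x_0|^2} - e^{-k\sigma^2}$$
violates (\ref{Linearized}) throughout a small closed ball $\mathcal{N}$ centered at $x_1$. For $\lambda$ small, $y_2 - w - \lambda\varphi$ is positive on the part of $K$ over $\partial\mathcal{N}$, and it vanishes at $(x_1,\,w(x_1))$. It thus has a nonpositive minimum over the interior of $\mathcal{N}$, a contradiction. This proves the dichotomy.

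Now assume that the contact set is empty, and take
$$\varphi = y_1 + y_1^{1 + \alpha/2} - 3|z|^2, \quad \mathcal{N} = \{|z| < \sigma,\ 0 < y_1 < \sigma^2\}.$$
In $\mathcal{N}$ the left side of (\ref{Linearized}) is at least $cy_1^{\alpha/2 - 1} - C$ and the right side is at most $Cy_1^{\alpha-1}$. We fix $\sigma$ so small that (\ref{Linearized}) fails throughout $\mathcal{N}$. On the faces $\{y_1 = 0\}$ and $\{|z| = \sigma\}$ of $\mathcal{N}$ we have $\varphi \leq 0$. Over the compact face $\{y_1 = \sigma^2\}$, the function $y_2 - w$ has a positive lower bound on $K$. Hence for $\lambda$ small, a negative infimum of $y_2 - w - \lambda\varphi$ on the part of $K$ over $\mathcal{N}$ would be attained over a point of $\mathcal{N}$. This is impossible, so $y_2 \geq w + \lambda\varphi$ on that part of $K$.
\end{proof}

\section{Blow-ups}\label{Blowups}

\subsection{Winding and Mass Bounds}
\begin{prop}\label{Bounds}
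If $\epsilon \leq \epsilon_0$, then there are constants $M$ and $C$, depending on $T$, such that
$$\{\theta < -M\} \subset E \subset \{\theta < M\} \text{ over } B_{\delta}, \quad \|T\|(B_{\rho}) \leq C\rho^n \text{ for } \rho < \delta.$$
\end{prop}
\begin{proof}
By Lemma \ref{Lift}(c) we can apply Proposition \ref{Harnack} with some finite $M_0$ and with $M_1 = \infty$. Thus $\theta \leq M_0 + \log 4$ on $E$ over $B_{\delta}$. The other inclusion is the mirror image of this one. For the mass bound, replace $E$ by $\{\theta < -M\}$ over $B_{\rho}$. The new boundary lies in a page and in the part of $\pi^{-1}(\partial B_{\rho})$ where $|\theta| \leq M$, so its area is at most $C\rho^n$. Now use Lemma \ref{Lift}(a) and (b).
\end{proof}

We can therefore define the finite monotone limits
$$\theta^+ = \lim_{\rho \rightarrow 0}\ \sup_{\widetilde{B}_{\rho} \cap E} \theta, \quad \theta^- = \lim_{\rho \rightarrow 0}\ \inf_{\widetilde{B}_{\rho} \setminus E} \theta,$$
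and we have $\theta^- \leq \theta^+$. By Proposition \ref{Bounds}, the function $g$ is bounded near $0$ and its dilates are locally bounded in $BV$. By (A), any sequence $\rho_k \rightarrow 0$ has a subsequence along which $\rho_k^{-1}T$ converges to a minimizer $T_{\infty}$ of $A_{\Phi_0}$ in $\R^{n+1}$ with boundary $\cur{\Gamma}$. Along this subsequence the sets $E_k = \rho_k^{-1}E$ converge in $L^1_{loc}$ to a set $E_{\infty}$ that is related to $T_{\infty}$ as in Lemma \ref{Lift}. We call $E_{\infty}$ a blow-up. It satisfies
$$\{\theta < \theta^-\} \subset E_{\infty} \subset \{\theta < \theta^+\}.$$

\subsection{Extreme Pages}
\begin{prop}\label{Pages}
The boundary of every blow-up contains $P_{\theta^+}$ and $P_{\theta^-}$.
\end{prop}
\begin{proof}
By Remark \ref{Reflection} it suffices to treat $\theta^+$, and we may assume that $\theta^+ = 0$. Suppose that $P_0 \not\subset \partial E_{\infty}$. Pages are regular sheets for $\Phi_0$, so the mirror image of Lemma \ref{Contact} shows that $\overline{E_{\infty}}$ is disjoint from $P_0$. Since $Z'$ is a compact set disjoint from $\Gamma$, there is $a > 0$ such that $\theta \leq -2a$ on $\overline{E_{\infty}}$ over $Z'$. By the volume estimate in (A), we have $\theta \leq -a$ on $\overline{E_k}$ over $Z'$ for $k$ large.

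Choose $a' > 0$ so small that $\frac{1}{4}e^{a} + \frac{3}{4}e^{-a'} > 1$. For $k$ large we have $\theta \leq a'$ on $\overline{E_k}$ over $\overline{Z}$, and the constant $\epsilon$ for $E_k$ tends to zero. Proposition \ref{Harnack} thus applies to $E_k$ with $M_0 = -a$ and $M_1 = a'$. It shows that the supremum of $\theta$ on $E$ over $B_{\delta\rho_k}$ is negative. This contradicts $\theta^+ = 0$.
\end{proof}

\begin{prop}\label{Quantized}
The difference $\theta^+ - \theta^-$ is an integer multiple of $2\pi$.
\end{prop}
\begin{proof}
Assume that $\theta^- < \theta^+$, and take a blow-up. By (A), almost every point of the two distinct pages $P_{\theta^{\pm}}$ lies in $\partial^*E_{\infty}$. The outer normal there is $e_{\theta}$, because $E_{\infty}$ is contained in $\{\theta < \theta^+\}$ and contains $\{\theta < \theta^-\}$. Since there is no cancellation in Lemma \ref{Lift}(a), we get
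$$\cur{P_{\theta^+}} + \cur{P_{\theta^-}} \leq T_{\infty}.$$
Hence $S = T_{\infty} - \cur{P_{\theta^-}}$ is a minimizer without boundary, and $\cur{P_{\theta^+}} \leq S$. By (C) there is a point of $\Gamma$ near which $S$ is a positive multiple of a smooth hypersurface. This hypersurface is divided by $\Gamma$ into a piece of $\pi(P_{\theta^+})$ and a second piece $\Sigma'$. Along $\Gamma$, the tangent half-hyperplane of $\Sigma'$ is the one opposite to $\pi(P_{\theta^+})$.

Near this point $\cur{P_{\theta^-}} + \cur{\Sigma'} \leq T_{\infty}$, with no cancellation in the sum, and the sum has no boundary. By (C) again, its support is a smooth hypersurface near some point of $\Gamma$. At that point the tangent half-hyperplane of $\Sigma'$ is also opposite to $\pi(P_{\theta^-})$. We conclude that $\pi(P_{\theta^-}) = \pi(P_{\theta^+})$.
\end{proof}

\section{Proof of Theorem \ref{Main}}\label{Proof}
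We first find one regular sheet in $T$, still assuming that $m = 1$.

\begin{prop}\label{OneSheet}
There is a regular sheet $\Sigma$, with $\partial\cur{\Sigma} = \cur{\Gamma}$ near the origin, such that either $T = \cur{\Sigma}$ or $2\cur{\Sigma} \leq T$ near the origin.
\end{prop}
\begin{proof}
By Proposition \ref{Quantized} we may assume that $\theta^- = 0$ and $\theta^+ = 2\pi j$ for an integer $j \geq 0$. Let $E' = \tau^{-j}E$, so that $E' \subset E$. Let $\eta$ be as in Lemma \ref{Wedge} and let $b = 2/(e^{-\eta} - e^{-2\eta})$. After a dilation we have $\epsilon \leq \eta$ and $\epsilon(2+b) \leq 3\epsilon_0$, and over $B_2$ we have
$$\{\theta < -\eta\} \subset E, \quad E' \subset \{\theta < \eta\},$$
as well as the inclusions of Proposition \ref{Bounds}. If $j = 0$, then Lemma \ref{Wedge} applies to $E$ and we are done. Assume that $j \geq 1$.

\smallskip
\emph{Step 1: an intermediate minimizer.} Over $B_2$, the set $G = E' \cup \{\theta < -\eta\}$ satisfies
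$$E' \subset G \subset E, \quad \{\theta < -\eta\} \subset G \subset \{\theta < \eta\}.$$
Let $W$ minimize $A_{\Phi}(\cdot\,;\,\widetilde{B}_1)$ among sets that lie between $E'$ and $E$ and agree with $G$ outside $\widetilde{B}_{1/2}$. It exists by the direct method, since $\theta$ is bounded on $E \setminus E'$.

The constraints $E'$ and $E$ can be dropped. Indeed, let $F$ differ from $W$ by a subset of $\widetilde{B}_{1/2}$ of finite volume. By (\ref{Submodular}) and the minimality of $E'$, the energy of $F \cup E'$ is at most that of $F$. By (\ref{Submodular}) and the minimality of $E$, the energy of $(F \cup E') \cap E$ is at most that of $F \cup E'$. The last set is admissible, so the energy of $F$ is at least that of $W$.

\smallskip
\emph{Step 2: $W$ is regular.} Let $t = 1 - be^{-\eta}$. Over $B_1$ we have $|\psi + be^{-\theta}| \leq 1$, so $\psi > t$ implies $\theta > \eta$. In particular $W \cap \{\psi > t\} \cap \widetilde{B}_1$ lies over $B_{1/2}$, and $be^{-\theta} < b$ on $\{\psi > t\}$. Lemma \ref{Comparison} with $\Omega = B_1$ gives $\psi \leq t$ on $W$, and hence
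$$be^{-\theta} \geq be^{-\eta} - 2 = be^{-2\eta} \quad \text{on } W \text{ over } B_1.$$
Together with its mirror image, this shows that $\{\theta < -2\eta\} \subset W \subset \{\theta \leq 2\eta\}$ over $B_1$. By Lemma \ref{Wedge}, near the origin $\partial W$ is a regular sheet $\Sigma$, the graph of a function $w$.

\smallskip
\emph{Step 3: $\Sigma$ is a sheet of $T$.} The dilates of $W$ converge to $\{\theta < \omega\}$ for some $\omega$. For any blow-up $E_{\infty}$ we have
$$\tau^{-j}E_{\infty} \subset \{\theta < \omega\} \subset E_{\infty}.$$
By Proposition \ref{Pages}, the page $P_0$ lies in the boundaries of both $E_{\infty}$ and $\tau^{-j}E_{\infty}$. Thus $\omega = 0$, that is, $\nabla w(0) = 0$.

We now apply Lemma \ref{Contact} with $F = E$. In its second case $E_{\infty}$ would contain $\{y_1 > 0,\ y_2 < \lambda y_1\}$, which is impossible since $P_0 \subset \partial E_{\infty}$. Hence $\Sigma \subset \partial E$ near the origin. The mirror image of this argument gives $\Sigma \subset \partial E'$. By (A) and the inclusions $E' \subset W \subset E$, the outer normals of the three sets agree almost everywhere on $\Sigma$. So $\partial\cur{E}$ contains the two disjoint sheets $\Sigma$ and $\tau^j\Sigma$, with the same orientation. They have the same projection, and Lemma \ref{Lift}(a) gives $2\cur{\Sigma} \leq T$.
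\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{Main}:}]
Assume first that $m = 1$. If $2\cur{\Sigma} \leq T$ in Proposition \ref{OneSheet}, then $2\cur{\Sigma} - T$ has boundary $\cur{\Gamma}$ near the origin and minimizes for the integrand $\Phi(X,\,-p)$. We can thus apply Proposition \ref{OneSheet} to it, and continue. Each repetition lowers the upper density of the current at $0$ by one. This density is finite by Proposition \ref{Bounds}, so the process stops. Using (\ref{Splitting}), we conclude for any $m$ that near the origin
$$T = \sum_{i = 1}^{Q+m} \cur{\Sigma_i} + \sum_{l = 1}^{Q} \cur{\Sigma_l'}$$
for some $Q \geq 0$, with no cancellation. Here $\Sigma_i$ and $\Sigma_l'$ are $C^{1,\alpha}$ hypersurfaces, smooth away from $\Gamma$, with boundaries $\cur{\Gamma}$ and $-\cur{\Gamma}$ respectively.

Suppose that $Q = 0$. Two sheets with different tangent half-hyperplanes at $0$ meet only along $\Gamma$ near $0$. If the tangents agree, we may write the sheets as graphs of functions $w_1,\,w_2$ with $\nabla w_1(0) = \nabla w_2(0) = 0$. Their sum is also the sum of the graphs of $\min\{w_1,\,w_2\}$ and $\max\{w_1,\,w_2\}$, so the subgraph $F$ of the maximum is a minimizer in $\{y_1 > 0\}$ near $0$. We apply Lemma \ref{Contact} to $F$ and each $w_i$. The second case is excluded because the maximum is $o(|x|)$. Thus $w_1 = w_2$ near $0$, and (i) holds.

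Suppose that $Q \geq 1$, and return to the original coordinates, in which $\Phi$ is smooth. Each current $\cur{\Sigma_i} + \cur{\Sigma_l'}$ is a minimizer without boundary. By (C), the tangent half-hyperplanes of $\Sigma_i$ and $\Sigma_l'$ are opposite at almost every point of $\Gamma$ near $0$, and by continuity they are opposite at $0$. Thus $\Sigma_i \cup \Gamma \cup \Sigma_l'$ is a Lipschitz graph near $0$, and it is smooth by (D). Two of these graphs that share an index agree on an open set, so by (D) they all coincide near $0$. This is (ii).
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{Plateau}:}]
The points of $\Gamma$ of types (i) and (ii) form disjoint open sets, so all points have the same type. Let $X_0$ be a point of $\spt T$ farthest from the origin. If $X_0 \notin \Gamma$, then near $X_0$ some minimizing set or its complement lies inside a sphere and touches it, contrary to Remark \ref{Touching}. For the same reason $X_0$ is not of type (ii). Hence all points of $\Gamma$ are of type (i). When $n = 2$, it follows from (C) that $\spt T$ is a compact surface with boundary $\Gamma$. The farthest point argument shows that every component meets $\Gamma$. So the surface is connected, and its multiplicity is one.
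\end{proof}

\section{Discussion}\label{Discussion}

\subsection{Higher Regularity}
If $\Gamma$ is of class $C^{k,\alpha}$ with $k \geq 2$, then so are the sheets in Theorem \ref{Main}, by boundary Schauder theory \cite{GT}. In particular, a smooth Jordan curve in $\R^3$ can only bound compactly supported minimizers that are smoothly embedded up to the boundary, for every elliptic integrand that is independent of $X$. In higher dimensions the singular set stays away from $\Gamma$, although it need not be empty \cite{Mor}.

\subsection{The Case of Area}
When $\Phi(X,\,p) = |p|$, the argument gives a proof of the theorems of \cite{HS} and \cite{W} that does not use the monotonicity formula. It also avoids proving an excess decay estimate near a plane with multiplicities $Q$ and $Q+1$. The auxiliary minimizer $W$ is the only object whose regularity up to $\Gamma$ we need before applying the Hopf lemma.

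\subsection{Limitations}
Theorem \ref{Main} gives no lower bound for the size of the neighborhood in terms of the mass of $T$, and none is possible even for area. Half of Enneper's surface is area-minimizing and is bounded by a line \cite{W2}. Its blow-downs have bounded mass ratios and unbounded curvature near the origin. Our proof also uses the orientation in an essential way, since it is what makes $E$ and its images under the deck group nested. We make no claim about minimizers modulo two.

\begin{thebibliography}{DRR}

\bibitem[Al1]{All1} W. K. Allard, A characterization of the area integrand, \emph{Symposia Mathematica} XIV, Academic Press, 1974, 429--444.

\bibitem[Al2]{All2} W. K. Allard, On the first variation of a varifold: boundary behavior, \emph{Ann. of Math.} 101 (1975), 418--446.

\bibitem[ASS]{ASS} F. J. Almgren, R. Schoen and L. Simon, Regularity and singularity estimates on hypersurfaces minimizing parametric elliptic variational integrals, \emph{Acta Math.} 139 (1977), 217--265.

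\bibitem[Ar]{Ar} N. Aronszajn, A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order, \emph{J. Math. Pures Appl.} 36 (1957), 235--249.

\bibitem[B]{B} K. Brakke, Soap films and covering spaces, \emph{J. Geom. Anal.} 5 (1995), 445--514.

\bibitem[DM]{DM} G. De Philippis and F. Maggi, Regularity of free boundaries in anisotropic capillarity problems and the validity of Young's law, \emph{Arch. Ration. Mech. Anal.} 216 (2015), 473--568.

\bibitem[DP]{DP} G. De Philippis and E. Paolini, A short proof of the minimality of Simons cone, \emph{Rend. Semin. Mat. Univ. Padova} 121 (2009), 233--241.

\bibitem[DR]{DR} A. De Rosa, Lectures on existence and regularity of anisotropic minimal surfaces, arXiv:2608.10275.

\bibitem[DRR]{DRR} A. De Rosa and R. Resende, Boundary regularity for anisotropic minimal Lipschitz graphs, \emph{Comm. Partial Differential Equations} 49 (2024).

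\bibitem[DS]{DS} F. Duzaar and K. Steffen, Optimal interior and boundary regularity for almost minimizers to elliptic variational integrals, \emph{J. Reine Angew. Math.} 546 (2002), 73--138.

\bibitem[F]{Fed} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem[GG]{GG} M. Giaquinta and E. Giusti, Global $C^{1,\alpha}$-regularity for second order quasilinear elliptic equations in divergence form, \emph{J. Reine Angew. Math.} 351 (1984), 55--65.

\bibitem[GT]{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem[H]{H} R. Hardt, On boundary regularity for integral currents or flat chains modulo two minimizing the integral of an elliptic integrand, \emph{Comm. Partial Differential Equations} 2 (1977), 1163--1232.

\bibitem[HS]{HS} R. Hardt and L. Simon, Boundary regularity and embedded solutions for the oriented Plateau problem, \emph{Ann. of Math.} 110 (1979), 439--486.

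\bibitem[K]{K} N. V. Krylov, Boundedly inhomogeneous elliptic and parabolic equations in a domain, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 47 (1983), 75--108.

\bibitem[MY]{MY} C. Mooney and Y. Yang, The anisotropic Bernstein problem, \emph{Invent. Math.} 235 (2024), 211--232.

\bibitem[Mo]{Mor} F. Morgan, The cone over the Clifford torus in $\R^4$ is $\Phi$-minimizing, \emph{Math. Ann.} 289 (1991), 341--354.

\bibitem[QWW]{QWW} Z. Qian, S. Wang and J. Wei, Entire anisotropic minimal graphs over Lawson cones, arXiv:2612.34675.

\bibitem[SW]{SW} B. Solomon and B. White, A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals, \emph{Indiana Univ. Math. J.} 38 (1989), 683--691.

\bibitem[St]{St} S. Steinbr\"{u}chel, Boundary regularity of minimal oriented hypersurfaces on a manifold, \emph{ESAIM Control Optim. Calc. Var.} 28 (2022).

\bibitem[W1]{W} B. White, Regularity of area-minimizing hypersurfaces at boundaries with multiplicity, in \emph{Seminar on Minimal Submanifolds}, Ann. of Math. Stud. 103, Princeton Univ. Press, 1983, 293--301.

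\bibitem[W2]{W2} B. White, Half of Enneper's surface minimizes area, in \emph{Geometric Analysis and the Calculus of Variations}, International Press, 1996, 361--367.

\end{thebibliography}

\end{document}
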